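\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{enumitem}
\renewcommand\labelenumi{(\alph{enumi})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\mK}{\mathbb{K}}
\newcommand{\mM}{\mathbb{M}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\Grad}{\nabla}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\ve}{{\bf e}}
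\newcommand{\vm}{{\bf m}}
\newcommand{\vq}{{\bf q}}
\newcommand{\vu}{{\bf u}}
\newcommand{\vv}{{\bf v}}
\newcommand{\vw}{{\bf w}}
\newcommand{\vx}{{\bf x}}
\newcommand{\vy}{{\bf y}}
\newcommand{\vz}{{\bf z}}
\newcommand{\vF}{{\bf F}}
\newcommand{\vn}{\boldsymbol{\nu}}
\newcommand{\dx}{\,{\rm d}\vx}
\newcommand{\dt}{\,{\rm d}t}
\renewcommand{\rho}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Cc}{C^\infty_{\rm c}}
\newcommand{\Cweak}{C_{\rm weak}}
\newcommand{\name}[1]{\textsc{#1}}

\begin{document}

\title{Non-uniqueness of admissible weak solutions to the isentropic compressible Euler equations for generic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Initial data for which the isentropic Euler equations have infinitely many admissible weak solutions (`wild' data) are known to be dense in $L^r$. We prove that they are \emph{generic}, in two and three space dimensions. They contain an open and dense subset of $L^\infty$. Among perturbations of a constant state supported in a given ball, they are residual in $L^2$, in $C^0$, and in $H^s$ up to the exponents $s=7/4$ (in 2-D) and $s=2$ (in 3-D) at which the local theory for irrotational flow begins. The solutions are global in time and satisfy the local energy inequality for $t>0$. Smooth data lose uniqueness as well. On a sufficiently large torus, every localized perturbation with positive excess mass, however small and smooth, has infinitely many finite-energy weak solutions. The key step shows that a solution which is unique invades a constant state no faster than sound, so that Sideris' blow-up argument becomes a proof of non-uniqueness. For this we build approximate solutions which reinvest the energy they have dissipated in a Reynolds stress, placed where the compression is strongest.
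\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The isentropic compressible Euler system}

We consider the system
\begin{align}
\partial_t\rho+\Div\vm&=0,\label{eq:mass}\\
\partial_t\vm+\Div\mK(\rho,\vm)&=0,\qquad \mK(\rho,\vm):=\frac{\vm\otimes\vm}{\rho}+p(\rho)\id,\label{eq:mom}
\end{align}
for a density $\rho\ge0$ and a momentum $\vm=\rho\vu$ on $\T^n=(\R/L\Z)^n$, where $n\in\{2,3\}$ and $L>0$. Functions on $\T^n$ are identified with periodic functions on $\R^n$. As in \cite{BM}, the pressure is
\begin{equation}\label{eq:gamma}
p(\rho)=\kappa\rho^\gamma,\qquad\kappa>0,\quad 1<\gamma\le1+\tfrac2n .
\end{equation}
With $P:=p/(\gamma-1)$ and $\alpha:=\frac1{\gamma-1}-\frac n2\ge0$, the energy density and the energy are
$$
E=\frac{|\vm|^2}{2\rho}+P(\rho)=\half\tr\mK+\alpha p(\rho),\qquad\sE=\int_{\T^n}E\dx .
$$
At $\rho=0$ we set $|\vm|^2/\rho=0$ if $\vm=0$, and $|\vm|^2/\rho=\infty$ otherwise. Initial data $(\rho_0,\vm_0)$ always have positive mass and finite energy $\sE_0$.

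\subsection{Admissible weak solutions}

The local energy inequality reads
\begin{equation}\label{eq:energy}
\partial_tE+\Div\Big[\big(E+p(\rho)\big)\frac{\vm}{\rho}\Big]\le0 .
\end{equation}

\begin{defn}\label{defn:sol}
\begin{enumerate}
\item A \emph{finite-energy weak solution} is a distributional solution
$$(\rho,\vm)\in\Cweak\big([0,\infty);L^\gamma\times L^{\frac{2\gamma}{\gamma+1}}\big)$$
of \eqref{eq:mass}, \eqref{eq:mom} which equals $(\rho_0,\vm_0)$ at $t=0$ and satisfies $\sE(t)\le\sE_0$ for all $t$.
\item It is \emph{admissible after $t_0$} if $\rho$, $1/\rho$ and $\vm$ are locally bounded in $(t_0,\infty)\times\T^n$ and \eqref{eq:energy} holds there in the sense of distributions. It is \emph{admissible} if this is true with $t_0=0$.
\end{enumerate}
\end{defn}

\begin{rem}\label{rem:bounded}
Weak continuity and $\sE(t)\le\sE_0$ imply that $(\rho,\vm/\sqrt\rho)$ attains its initial value strongly in $L^\gamma\times L^2$. So there is no energy jump at $t=0$. In contrast to \cite{BM}, we do not require that the solution stays bounded as $t\to0$, and several of our results concern unbounded data.
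\end{rem}

\subsection{Non-uniqueness and the size of the set of wild initial data}

The first data with infinitely many admissible weak solutions, now called \emph{wild}, were obtained through convex integration by \name{De~Lellis}-\name{Sz\'ekelyhidi}~\cite{DS}. Further examples are due to \name{Chiodaroli}~\cite{Chi} and \name{Feireisl}~\cite{Fei}, and Riemann data containing a shock are wild \cite{CDK,KM}. \name{Chiodaroli et al.}~\cite{CKMS} found smooth data which lose uniqueness after a finite time. These data are tuned so that a whole compression wave collapses at once.

Density of wild data was shown for incompressible flow by \name{Sz\'ekelyhidi}-\name{Wiedemann}~\cite{SW}. For \eqref{eq:mass}, \eqref{eq:mom} it was proven by \name{Chen}-\name{Vasseur}-\name{Yu}~\cite{CVY} with a global energy inequality, and by \name{Chiodaroli}-\name{Feireisl}~\cite{CF} with \eqref{eq:energy} for short times. \name{Boutros}-\name{Markfelder}~\cite{BM} obtained it with \eqref{eq:energy} on arbitrary time intervals. In these density theorems the wild datum is itself an output of convex integration, and nothing is learned about the data next to it.

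A dense set may still be negligible, and some results suggest that wild data are exceptional. \name{Feireisl}-\name{Klingenberg}-\name{Markfelder}~\cite{FKM} showed that a certain class of wild data for the full Euler system is nowhere dense in $L^1$. \name{Galeati}~\cite{Gal} proved that the 2-D incompressible Euler equations are well-posed for generic $L^2$ data.

We show that for \eqref{eq:mass}, \eqref{eq:mom} non-uniqueness is the generic behavior. Our proofs do not modify the datum. They give explicit conditions under which a \emph{prescribed} datum has infinitely many solutions, and these conditions hold generically.

\subsection{Outline of this paper}

The main results are stated in Sect.~\ref{sec:result}. In Sect.~\ref{sec:ci} we use convex integration to reduce them to an estimate for the first time at which energy can be lost. Sect.~\ref{sec:bb} introduces the approximate solutions which provide this estimate. The theorems are proven in Sect.~\ref{sec:proof}, and Sect.~\ref{sec:remarks} compares them with \cite{BM}. The appendix contains some pointwise inequalities.

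\section{Statement of the main results}\label{sec:result}

\begin{defn}
A datum is \emph{wild} if it has infinitely many admissible weak solutions which are pairwise distinct on $(0,T)$ for every $T>0$.
\end{defn}

Fix $\ov\rho>0$, let $\ov c:=\sqrt{p'(\ov\rho)}$ be the speed of sound, and let $B_R$ be the ball of radius $R$ around the origin.

\begin{thm}\label{thm:baire}
Let $0<R<L/2$, $0<\rho_*<\ov\rho$, $2\le r\le\infty$ and
$$0\le s<1+\frac{n+1}{2r}.$$
Let $X$ be the closure in $W^{s,r}(\T^n)$ of the set of data with $(\rho_0-\ov\rho,\vm_0)\in\Cc(B_R)$ and $\rho_0\ge\rho_*$. Then the wild data contain a dense $G_\delta$ subset of $X$.
\end{thm}

For $r=\infty$ one obtains $C^0$ and the little H\"older spaces. For $r=2$ the range is $s<7/4$ if $n=2$, and $s<2$ if $n=3$.

\begin{rem}
The proof only perturbs the density near $\partial B_R$. Thus it also applies if $X$ is generated by irrotational data, or by data with $\vm_0=0$. For irrotational flow, $7/4$ and $2$ are exactly the exponents above which \name{Smith}-\name{Tataru}~\cite{ST} provide local solutions with gradient in $L^1_tL^\infty_x$, the regularity that gives weak-strong uniqueness. Examples of instantaneous loss of regularity for quasilinear wave equations at the 3-D threshold go back to \name{Lindblad}~\cite{Lin}.
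\end{rem}

Smooth data are not wild, since they have a classical solution for a short time. The next theorem shows that they typically lose uniqueness later.

\begin{thm}\label{thm:smooth}
Let $(\rho_0,\vm_0)$ have finite energy in $B_R$ and equal $(\ov\rho,0)$ outside $B_R$. Assume that for some $k>0$ and some unit vector $\vn$
\begin{equation}\label{eq:sideris}
\int_{B_R}\Big(\rho_0-\ov\rho+\frac{\vm_0\cdot\vn}{\ov c}\Big)e^{k\vx\cdot\vn}\dx>0 .
\end{equation}
Then there is $T<\infty$ with the following property. On every torus of period $L>2(R+\ov cT)$ there exist $t_*\le T$ and infinitely many finite-energy weak solutions which coincide on $[0,t_*]$, are admissible after $t_*$, and are pairwise distinct on every interval $(t_*,t)$.

Condition \eqref{eq:sideris} holds whenever $\int(\rho_0-\ov\rho)\dx>0$. It defines an open and dense set, in the $C^\infty$ topology, of the smooth data with $\rho_0>0$ which equal $(\ov\rho,0)$ outside $B_R$.
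\end{thm}

In $L^\infty$ no assumption on the support is needed.

\begin{thm}\label{thm:bounded}
The wild data contain an open and dense subset of
$$\big\{(\rho_0,\vm_0)\in L^\infty(\T^n)\,\big|\,{\rm ess\,inf}\,\rho_0>0\big\}$$
with respect to the $L^\infty$-norm.
\end{thm}

\section{Convex integration}\label{sec:ci}

\subsection{Preliminaries}

We need one convex integration result. It combines Props.~3.1 and 3.5\,(a) of \cite{BM}, which rest on \cite{Mar,BMT}. In the notation of \cite{BM} we have $\mS=\mathbb U+q\id$, and the period $L$ can be scaled to $1$.

\begin{prop}[{\cite{BM}}]\label{prop:ci}
Let $\rho>0$, $\ov\vm$, $\vF$ and a symmetric matrix field $\mS$ be smooth on $[t_1,t_2]\times\T^n$, and set $\ov E:=\half\tr\mS+\alpha p(\rho)$. Assume that
$$
\partial_t\rho+\Div\ov\vm=0,\quad\partial_t\ov\vm+\Div\mS=0,\quad\partial_t\ov E+\Div\vF\le0,\quad\mS>\mK(\rho,\ov\vm).
$$
Then there are infinitely many $\vm\in\Cweak([t_1,t_2];L^2)\cap L^\infty$ such that $(\rho,\vm)$ solves \eqref{eq:mass} and \eqref{eq:mom}, $\vm=\ov\vm$ at $t_1$ and $t_2$, and for all smooth $\psi\ge0$
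\begin{equation}\label{eq:ci-energy}
\int_{t_1}^{t_2}\!\!\int_{\T^n}\Big[E\,\partial_t\psi+(E+p)\frac\vm\rho\cdot\Grad\psi\Big]\dx\dt\ge\Big[\int_{\T^n}\ov E\psi\dx\Big]_{t_1}^{t_2}.
\end{equation}
\end{prop}

\subsection{Dissipative solutions and the first loss of energy}

The following notion is that of \cite{BFH,FLMS}, written in terms of the total stress.

\begin{defn}
A \emph{dissipative solution} consists of $(\rho,\vm)$, weakly continuous as in Defn.~\ref{defn:sol} and equal to $(\rho_0,\vm_0)$ at $t=0$, and symmetric matrix-valued measures $\mS(t)$, weakly-$*$ measurable in $t$. We require \eqref{eq:mass}, $\partial_t\vm+\Div\mS=0$, and for a.e.~$t$
$$
\mS\ge\mK(\rho,\vm),\qquad\sE^{\rm tot}(t):=\half\tr\mS(t)(\T^n)+\alpha\int_{\T^n}p(\rho)\dx\le\sE_0 .
$$
\end{defn}

The map $\mK$ is convex and lower semicontinuous in the sense of quadratic forms, and $\alpha\ge0$. Hence averages and weak limits of dissipative solutions are again dissipative solutions, and $\sE^{\rm tot}$ is convex. This is the only use of the upper bound in \eqref{eq:gamma}. The energy $\sE(t)$ of $(\rho,\vm)(t)$ is at most $\sE_0$ for every $t$. Every datum has a dissipative solution, see Lemma~\ref{lemma:limit}. We define
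$$
t_*:=\inf\big\{t\ge0\,\big|\,\sE(t)<\sE_0\text{ for some dissipative solution}\big\}\in[0,\infty].
$$

\subsection{Existence of infinitely many admissible weak solutions}

\begin{prop}\label{prop:criterion}
\begin{enumerate}
\item Up to time $t_*$ all dissipative solutions coincide and satisfy $\mS=\mK(\rho,\vm)$.
\item If $t_*<\infty$, there are infinitely many finite-energy weak solutions which are admissible after $t_*$ and pairwise distinct on every interval $(t_*,t)$.
\end{enumerate}
In particular, a datum is wild if and only if $t_*=0$.
\end{prop}

\begin{proof}
For $t<t_*$ we have $\sE(t)=\sE_0$, which forces $\mS=\mK$. If two dissipative solutions differed at such a time, their average would have smaller energy by strict convexity. This proves (a). We prove (b) in four steps.

\emph{Step 1: An energy gap.} Choose $s_j\ge t_*$ with $s_j\to t_*$, and dissipative solutions with $\sE(s_j)<\sE_0$. Continue the $j$-th one after $s_j$ by a dissipative solution whose datum is its state at $s_j$. From then on $\sE^{\rm tot}\le\sE(s_j)$. The average with weights $2^{-j}$ is a dissipative solution $(\rho,\vm,\mS)$ with
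$$\sE^{\rm tot}\le\sE_0-\Gamma,$$
where we may take $\Gamma$ continuous, bounded, non-decreasing and positive on $(t_*,\infty)$.

\emph{Step 2: Smoothing in space.} Let $\sigma$ be a smooth function which vanishes for $t\le t_*$ and has $\ddot\sigma>0$ for $t>t_*$. For $\vv\in\R^n$ set
\begin{align*}
\rho^\vv(t,\vx)&:=\rho(t,\vx-\sigma\vv),\qquad\vm^\vv(t,\vx):=(\vm+\dot\sigma\rho\vv)(t,\vx-\sigma\vv),\\
\mS^\vv(t,\vx)&:=\big(\mS+\dot\sigma(\vm\otimes\vv+\vv\otimes\vm)+\dot\sigma^2\rho\,\vv\otimes\vv\big)(t,\vx-\sigma\vv).
\end{align*}
These fields satisfy \eqref{eq:mass}, $\mS^\vv\ge\mK(\rho^\vv,\vm^\vv)$, and $\partial_t\vm^\vv+\Div\mS^\vv=\ddot\sigma\rho^\vv\vv$. Let $\langle\cdot\rangle$ be the average over $\vv$ with respect to the standard Gaussian measure. Integration by parts gives $\langle\rho^\vv\vv\rangle=-\sigma\Grad\langle\rho^\vv\rangle$. So the inertial force is produced by a \emph{positive} pressure, and
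$$
\widehat\rho:=\langle\rho^\vv\rangle,\qquad\widehat\vm:=\langle\vm^\vv\rangle,\qquad\widehat\mS:=\langle\mS^\vv\rangle+\sigma\ddot\sigma\,\widehat\rho\,\id
$$
solve the two linear equations, with $\widehat\mS\ge\mK(\widehat\rho,\widehat\vm)$ by Jensen's inequality. The total energy increases by at most $\frac n2(\dot\sigma^2+\sigma\ddot\sigma)\int\rho_0\dx$. This is at most $\Gamma/2$ if $\ddot\sigma(t)\le\ep_0\Gamma(t)e^{-(t-t_*)}$ with $\ep_0$ small.

Locally uniformly in $t>t_*$, the new fields are bounded in every $C^k(\T^n)$ and $\widehat\rho$ is bounded away from zero. By the equations, $\widehat\rho$ and $\widehat\vm$ are locally Lipschitz in $t$ with values in $C^k$.

\emph{Step 3: Smoothing in time.} Let $(\chi_j)$ be a locally finite smooth partition of unity of $(t_*,\infty)$ with compact supports. Let $(\rho_j,\vm_j,\mS_j)$ be the mollification in time of $(\widehat\rho,\widehat\vm,\widehat\mS)$ at a small scale $\tau_j$. Mass and momentum are conserved, so there are smooth $\phi$ and $\vw$ of mean zero with
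$$
\Delta\phi=\sum\chi_j'(\rho_j-\widehat\rho)=\sum\chi_j'\rho_j,\qquad\Delta\vw=\sum\chi_j'(\vm_j-\widehat\vm)=\sum\chi_j'\vm_j .
$$
The two linear equations then hold for
\begin{gather*}
\rho^\sharp:=\sum\chi_j\rho_j,\qquad\vm^\sharp:=\sum\chi_j\vm_j-\Grad\phi,\\
\mS^\flat:=\sum\chi_j\mS_j-\Grad\vw-\Grad\vw^\top+(\Div\vw+\partial_t\phi)\id .
\end{gather*}
Note that $\Delta\partial_t\phi=\sum\chi_j''(\rho_j-\widehat\rho)-\Div\Delta\vw$. Thus $\Grad\phi$, $\partial_t\phi$ and $\Grad\vw$ are smaller than any given positive continuous function of $t$ if the $\tau_j$ are small enough. Using Jensen's inequality again, we can arrange that
$$
\mS^\flat\ge\mK(\rho^\sharp,\vm^\sharp)-\frac{\Gamma}{4nL^n}\id,\qquad\sE^{\rm tot}\le\sE_0-\frac\Gamma4,
$$
and that $(\rho^\sharp,\vm^\sharp)(t)\rightharpoonup(\rho,\vm)(t_*)$ as $t\downarrow t_*$.

Put $\mS^\sharp:=\mS^\flat+\lambda(t)\id$, where $\lambda$ is chosen so that the total energy equals $\sE_0$. Then $\lambda$ is smooth and $\lambda\ge\Gamma/(2nL^n)$, so $\mS^\sharp>\mK(\rho^\sharp,\vm^\sharp)$. The corresponding energy density $\ov E$ has constant integral. As in \cite{BM}, we may therefore take $\vF:=-\Grad\Delta^{-1}\partial_t\ov E$.

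\emph{Step 4: Convex integration.} Split $(t_*,\infty)$ into intervals $[t_j,t_{j+1}]$, $j\in\Z$, and apply Prop.~\ref{prop:ci} on each of them. The $i$-th solution is defined by taking the $i$-th choice on every interval, and the solution from (a) on $[0,t_*]$. The boundary terms in \eqref{eq:ci-energy} cancel, so \eqref{eq:energy} holds for $t>t_*$. Test functions $\psi=\psi(t)$ give $\sE(t)\le\sE_0$. This bound makes the solution Lipschitz in time with values in the distributions. Since it agrees with $(\rho^\sharp,\vm^\sharp)$ at the times $t_j$, it is weakly continuous at $t_*$ and solves the equations across $t_*$.
\end{proof}

\begin{rem}
Restarting a dissipative solution in order to lower its energy is a device from \cite{BFH,FJL}. For incompressible flow, see also the recent work of \name{Demmel}-\name{Wiedemann}~\cite{DW}, who obtain energy-admissible weak solutions for every $L^2$ datum. Prop.~\ref{prop:criterion} does not tell us whether $t_*$ is finite for any given datum. This is the subject of the rest of the paper.
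\end{rem}

\section{Building blocks: approximate solutions with a feedback stress}\label{sec:bb}

\subsection{Construction}

For $\vw\in C^1(\T^n;\R^n)$ we define the maximal rate of compression
$$
\Lambda[\vw]:=\max_{\vx\in\T^n,\ |\ve|=1}\big(-\ve\cdot\Grad\vw(\vx)\,\ve\big)\ge0 .
$$
Let $\mM[\vw]:=0$ if $\Lambda[\vw]=0$. Otherwise let $\mM[\vw]$ be the constant multiple of the field
$$
\vx\mapsto\int_{S^{n-1}}\Big(-\ve\cdot\Grad\vw(\vx)\,\ve-\half\Lambda[\vw]\Big)_+\ve\otimes\ve\,{\rm d}\ve
$$
for which $\int\tr\mM[\vw]\dx=\min\{\Lambda[\vw],1\}$. The map $\mM:C^1\to L^1$ is continuous, and pointwise
\begin{equation}\label{eq:M}
\mM[\vw]\ge0,\qquad\mM[\vw]:\Grad\vw\le-\half\Lambda[\vw]\,\tr\mM[\vw].
\end{equation}

Let $\ep,g_0\in(0,1]$, let $\omega_\ep$ be an even standard mollifier in space, and write $\vu_\ep:=\omega_\ep*\vu$. We consider
\begin{gather}
\partial_t\rho+\Div(\rho\vu)=0,\qquad
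\partial_t(\rho\vu)+\Div\big(\mK(\rho,\rho\vu)+\fR\big)=-\ep\Delta^4\vu-\sqrt\ep\,\vu,\label{eq:approx}\\
\fR=g\,\omega_\ep*\mM[\vu_\ep],\qquad\dot g=\tfrac14\,g\,\Lambda[\vu_\ep]\min\{\Lambda[\vu_\ep],1\},\qquad g(0)=g_0.\label{eq:feedback}
\end{gather}
The initial density is $\omega_\ep*\rho_0+\ep$ and the initial momentum is $\omega_\ep*\vm_0$. Their energy $\sE_0^\ep$ tends to $\sE_0$ as $\ep\to0$. The function $g=g(t)$ is non-decreasing and bounds the stress: $\fR\ge0$ and $\int\tr\fR\dx\le g$.

From now on, $o(1)$ denotes a number, or a function of $t$, which tends to zero (in $L^1_{\rm loc}$) as $\ep\to0$ \emph{with $g_0$ fixed}.

\begin{lemma}\label{lemma:approx}
System \eqref{eq:approx}, \eqref{eq:feedback} has a global solution with $0<\rho\in C^1$ and $\vu\in C_tC^2_x\cap L^2_tH^8_x\cap H^1_tL^2_x$ locally in time. It satisfies
\begin{gather}
\sE(t)+2g(t)+\int_0^t\big(\ep\|\Delta^2\vu\|_{L^2}^2+\sqrt\ep\,\|\vu\|_{L^2}^2\big)\le\sE_0^\ep+2g_0,\label{eq:balance}\\
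\Lambda(t):=\Lambda[\vu(t)]\le1+4\,\frac{\dot g}g+o(1).\label{eq:Lambda}
\end{gather}
\end{lemma}

\begin{proof}
We use the Galerkin method, with $\vu$ a trigonometric polynomial of degree at most $N$ and the continuity equation solved along characteristics. Schauder's theorem gives a local solution. By \eqref{eq:M},
$$
\int\fR:\Grad\vu\dx=g\int\mM[\vu_\ep]:\Grad\vu_\ep\dx\le-2\dot g .
$$
Testing with $\vu$ therefore yields \eqref{eq:balance} for the projected data, and the solution is global.

For fixed $\ep$ and uniformly in $N$, this bounds $\vu$ in $L^2_tH^4_x\subset L^2_tC^2_x$, and hence $\rho$, $1/\rho$ and $\Grad\rho$ in $L^\infty$. The force $\Div\fR$ is bounded too. Testing with $\partial_t\vu$ then bounds $\vu$ in $L^\infty_tH^4_x\cap H^1_tL^2_x$, which embeds compactly into $C_tC^2_x$. Since $\mM$ is continuous, we can let $N\to\infty$. The equation gives $\vu\in L^2_tH^8_x$.

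Finally, $\Lambda[\vu]\le\Lambda[\vu_\ep]+C\ep\|\vu\|_{H^4}$, and the last term is $o(1)$ by \eqref{eq:balance}. Together with \eqref{eq:feedback} this proves \eqref{eq:Lambda}.
\end{proof}

\begin{lemma}\label{lemma:limit}
Along any sequence with $\ep\to0$ and $g_0\to0$, a subsequence of $(\rho,\rho\vu)$ converges weakly, at every time, to a dissipative solution. Its energy satisfies
$$\sE(t)\le\sE_0-2\liminf g(t).$$
In particular, if $t_*>T$, then $g(T)\to0$.
\end{lemma}

\begin{proof}
With $\mS:=\mK+\fR$ the total energy is at most $\sE+\half g\le\sE_0^\ep+2g_0$. By \eqref{eq:balance}, the right-hand side of the momentum equation tends to zero in $L^2_tH^{-4}_x$. The claim follows from the Arzel\`a-Ascoli theorem and lower semicontinuity.
\end{proof}

\subsection{A local relative energy inequality}

Let $H(\rho):=P(\rho)-P(\ov\rho)-P'(\ov\rho)(\rho-\ov\rho)$. Let $\widetilde\vu$ be a smooth time-independent field on $\R^n$ with $\Div\widetilde\vu=0$ and $\widetilde\vu\cdot\Grad\widetilde\vu=0$. We set
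$$
\vv:=\vu-\widetilde\vu,\qquad\eta:=\half\rho|\vv|^2+H(\rho),\qquad\vq:=\eta\vu+\big(p(\rho)-p(\ov\rho)\big)\vv .
$$

\begin{lemma}\label{lemma:relative}
Let $0\le W\le1$ be a function on $[0,T]\times\T^n$ which is Lipschitz in $t$ and $C^4$ in $\vx$. If $\widetilde\vu\ne0$, assume that $W$ is supported in a fixed ball of radius less than $L/2$. Then $e(t):=\int W\eta\dx$ satisfies
\begin{equation}\label{eq:relative}
\dot e\le\int\big(\eta\,\partial_tW+\vq\cdot\Grad W\big)\dx+\|\Grad\widetilde\vu\|_\infty(2e+g)+g\|\Grad W\|_\infty\|\vv\|_\infty+o(1).
\end{equation}
The error is uniform for $W$ and $\widetilde\vu$ in bounded sets of $L^\infty_tC^4_x$.
\end{lemma}

\begin{proof}
From \eqref{eq:approx} and $\rho H'-H=p(\rho)-p(\ov\rho)$ we obtain
$$
\partial_t\eta+\Div\vq=-\rho\,\vv\otimes\vv:\Grad\widetilde\vu-\vv\cdot\big(\Div\fR+\ep\Delta^4\vu+\sqrt\ep\,\vu\big).
$$
Multiply by $W$ and integrate. The stress contributes
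$$\int\big(W\fR:\Grad\vu-W\fR:\Grad\widetilde\vu+\fR\vv\cdot\Grad W\big)\dx .$$
The first of these terms differs from $g\int W\mM[\vu_\ep]:\Grad\vu_\ep\dx\le0$ by at most $C\ep\|\Grad\vu\|_\infty=o(1)$. The other two appear in \eqref{eq:relative}.

The regularizing terms contribute at most
$$C\ep\big(1+\|\vu\|_{H^3}\big)\|\vu\|_{H^4}+C\sqrt\ep\,\|\vu\|_{L^2}.$$
By \eqref{eq:balance}, $\|\vu\|_{L^2_tH^4_x}\le C\ep^{-1/2}$ and $\|\vu\|_{L^2_tL^2_x}\le C\ep^{-1/4}$. Since $\|\vu\|_{H^3}\le C\|\vu\|_{H^4}^{3/4}\|\vu\|_{L^2}^{1/4}$, this contribution is $o(1)$.
\end{proof}

\subsection{Bounds for the velocity}

The definition of $\Lambda(t)$ implies the one-sided Lipschitz condition
\begin{equation}\label{eq:osl}
\big(\vu(t,\vy)-\vu(t,\vx)\big)\cdot(\vy-\vx)\ge-\Lambda(t)|\vy-\vx|^2\qquad\text{for all }\vx,\vy\in\R^n .
\end{equation}
It limits the velocity at a point in terms of the velocity ahead of that point.

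\begin{lemma}\label{lemma:velocity}
The following bounds hold with constants independent of $\ep$ and $g_0$.
\begin{enumerate}
\item Let $|\vn|=1$, $a,h>0$ and $Z:=\{\vx+s\vn+\vz\,|\,h\le s\le2h,\ \vz\perp\vn,\ |\vz|\le h\}$. If $|Z\cap\{|\vu|>a\}|<h^n$, then $\vu(\vx)\cdot\vn\le2a+3\Lambda h$.
\item $\|\vu\|_\infty\le C(1+\Lambda)$.
\item If ${\rm ess\,inf}\,\rho_0>0$, then $\|\vu(t)\|_\infty\le C(t^{b-1}+\Lambda t^b)$ for small $t>0$, where $b:=\frac2{n+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $|Z|\ge2h^n$, there are two points $\vy_\pm=\vx+s\vn\pm\vz$ in $Z$ with $|\vu(\vy_\pm)|\le a$. Adding \eqref{eq:osl} for these points gives
$$2s\,\vu(\vx)\cdot\vn\le2a\sqrt{s^2+h^2}+2\Lambda(s^2+h^2),$$
and the claim follows.

(b) Let $\vn=\vu(\vx)/|\vu(\vx)|$. For $|\vy-\vx-h\vn|\le h/2$, inequality \eqref{eq:osl} yields
\begin{equation}\label{eq:cone}
|\vu(\vx)|\le3|\vu(\vy)|+5\Lambda h .
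\end{equation}
Since the mass is positive and the energy is bounded, there is a point at which $|\vu|\le C$. For $h=2\sqrt nL$, one of its periodic copies can serve as $\vy$.

(c) Let $\psi$ be a cut-off function for a ball of radius $h/2$. The continuity equation gives
$$\Big|\frac{\rm d}{{\rm d}t}\Big(\int\rho\psi^2\dx\Big)^{1/2}\Big|\le\|\Grad\psi\|_\infty\|\sqrt\rho\,\vu\|_{L^2}\le\frac Ch .$$
Initially the square root is at least $h^{n/2}/C$. Take $h=C_1t^b$ with $C_1$ large. Then at time $t$ every such ball still has mass at least $h^n/C$, and so it contains a point with $|\vu|\le Ch^{-n/2}$. Now use \eqref{eq:cone}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Outline of the proof and comparison with the literature}

By Prop.~\ref{prop:criterion} we have to bound $t_*$ from above. For Thms.~\ref{thm:baire} and \ref{thm:smooth} we use the idea of \name{Sideris}~\cite{Sid}, see also \cite{Ram} for $n=2$. A moment of the solution satisfies a Riccati inequality as long as the disturbance spreads at the speed of sound. We take an exponential weight, as \name{Yordanov}-\name{Zhang}~\cite{YZ} did for semilinear wave equations. Two difficulties arise.

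\begin{itemize}[leftmargin=3cm]
\item[\textbf{Difficulty 1:}] For classical solutions the sonic bound comes from regularity. Weak solutions need not obey it, as shocks show. Localized relative energy arguments such as \cite{Wie} give a speed which depends on $L^\infty$ bounds. Before $t_*$ we know only that the solution is unique and conserves energy.
\item[\textbf{Difficulty 2:}] A positive stress could slow down fast pieces of gas, but it costs energy, and initially there is none to spare.
\end{itemize}

The feedback \eqref{eq:feedback} deals with both. We borrow an amount of energy $g_0$ and let it grow at the rate of compression. Either $g$ reaches a size independent of $g_0$, in which case energy can be lost without borrowing. Or $g$ stays small, and then \eqref{eq:Lambda} makes $\int\Lambda g^\theta\dt$ small for every $\theta>0$. By Lemma~\ref{lemma:velocity}, this is enough to control the velocity at the edge of the disturbance. A positive stress also appears in the scheme of \name{Cavalletti}-\name{Sedjro}-\name{Westdickenberg}~\cite{CSW}, as the multiplier of a monotonicity constraint. What matters here is that its size is tied to the dissipated energy.

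\subsection{Uniqueness implies sonic propagation}

\begin{prop}\label{prop:speed}
Let $(\rho_0,\vm_0)=(\ov\rho,0)$ outside $B_R$, and let $R+\ov cT<L/2$. If $t_*>T$, then for $t\le T$ the solution equals $(\ov\rho,0)$ outside $B_{R+\ov ct}$.
\end{prop}

\begin{proof}
Fix a small $a>0$. We take $g_0$ small and then $\ep$ small depending on $g_0$. By Lemma~\ref{lemma:limit}, $g(T)$ is then as small as we wish. From \eqref{eq:Lambda} we get, for $\theta>0$ and $t\le T$,
\begin{equation}\label{eq:osgood}
\int_0^t(1+\Lambda)g^\theta\le\Big(2T+\frac4\theta\Big)g(t)^\theta+o(1).
\end{equation}

\emph{Step 1: The weight.} Set $d:=g^{1/3}$ and $h:=g^{1/(3n)}\ge d$, and define $Y$ by
$$
Y(0)=R+a,\qquad\dot Y=\ov c+\gamma(2a+3\Lambda h).
$$
By \eqref{eq:osgood},
\begin{equation}\label{eq:front}
Y(t)+d+3h\le R+2a+(\ov c+2\gamma a)t<L/2 .
\end{equation}
Let $\zeta$ be smooth and non-decreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. On the fundamental cell put
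$$W:=\zeta\Big(\frac{|\vx|-Y}{d}\Big).$$
Its $C^4_x$-norm is bounded in terms of $g_0$, so Lemma~\ref{lemma:relative} applies with $\widetilde\vu=0$. We have $e(0)=o(1)$, and we claim that $e<g^{1/2}$ on $[0,T]$.

\emph{Step 2: The flux through the layer.} Suppose that $e\le g^{1/2}$ at some time. Let $Y\le|\vx|\le Y+d$ and $\vn=\vx/|\vx|$. The cylinder $Z$ of Lemma~\ref{lemma:velocity}\,(a) lies in $\{W=1\}$. By Lemma~\ref{lemma:pointwise}\,(a),
$$
|Z\cap\{|\vu|>a\}|\le Ca^{-2}g^{1/2}<g^{1/3}=h^n .
$$
Hence $\vu(\vx)\cdot\vn\le2a+3\Lambda h$, and Lemma~\ref{lemma:pointwise}\,(b) gives $\vq\cdot\vn\le\dot Y\eta$. Since $d$ is non-decreasing,
$$
\eta\,\partial_tW+\vq\cdot\Grad W\le\frac{\zeta'}{d}\big(\vq\cdot\vn-\dot Y\eta\big)\le0 .
$$

\emph{Step 3: Conclusion.} As long as $e\le g^{1/2}$, inequality \eqref{eq:relative} and Lemma~\ref{lemma:velocity}\,(b) show that
$$\dot e\le Cg^{2/3}(1+\Lambda)+o(1).$$
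Thus $e\le Cg^{2/3}+o(1)<g^{1/2}$ by \eqref{eq:osgood}, and the claim follows by continuity.

Now let $\ep\to0$ and $g_0\to0$. By \eqref{eq:front} and lower semicontinuity, the solution equals $(\ov\rho,0)$ for $|\vx|>R+2a+(\ov c+2\gamma a)t$. Finally let $a\to0$.
\end{proof}

\subsection{Proofs of Thms.~\ref{thm:baire} and \ref{thm:smooth}}

Assume that we are in the situation of Prop.~\ref{prop:speed}. By Prop.~\ref{prop:criterion}\,(a), $(\rho,\vm)$ is a weak solution on $[0,T]$. For $k>0$ and $|\vn|=1$ we set
$$
w:=e^{k(\vx\cdot\vn-R-\ov ct)},\qquad G_k(t):=\int_{B_{R+\ov ct}}\Big(\rho-\ov\rho+\frac{\vm\cdot\vn}{\ov c}\Big)w\dx .
$$
The solution is constant outside this ball, so we may test the equations with $w$ and $w\vn$. The terms which are linear in the perturbation cancel, and
$$
\dot G_k=\frac k{\ov c}\int_{B_{R+\ov ct}}Q\,w\dx,\qquad Q:=\rho(\vu\cdot\vn)^2+(\gamma-1)H(\rho)\ge0 .
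$$
Slicing the ball orthogonally to $\vn$ gives
$$
\int_{B_{R+\ov ct}}w\dx\le C(R+\ov ct)^{\frac{n-1}2}k^{-\frac{n+1}2}.
$$
Let $V=V(t)$ be any upper bound for this integral, and let $\beta:=\frac{2\gamma}{\gamma+1}\in(1,2)$. Lemma~\ref{lemma:pointwise}\,(c) and H\"older's inequality yield
$$\frac{G_k}V\le C\big(I^{1/2}+I^{1/\beta}\big),\qquad I:=\frac1V\int Qw\dx.$$
If $G_k(0)>0$, we conclude that
\begin{equation}\label{eq:riccati}
\dot G_k\ge c_0\,kV\min\Big\{\Big(\frac{G_k}V\Big)^2,\Big(\frac{G_k}V\Big)^\beta\Big\}\qquad\text{on }[0,T],
\end{equation}
where $c_0>0$ depends only on $\ov\rho$ and $p$. On the other hand, $G_k$ is finite on $[0,T]$ because the energy is bounded.

\begin{proof}[Proof of Thm.~\ref{thm:smooth}]
Condition \eqref{eq:sideris} says that $G_k(0)>0$. Take $V=C(1+t)^{(n-1)/2}$. Since $G_k\ge G_k(0)$ and $V\ge V(0)$, inequality \eqref{eq:riccati} implies
$$\dot G_k\ge c_1G_k^\beta\,(1+t)^{-\frac{n-1}2},$$
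with $c_1>0$ independent of $L$. For $n\le3$ the last factor is not integrable at infinity. Hence $G_k$ becomes infinite before some time $T$ which does not depend on $L$. For this $T$ and $L>2(R+\ov cT)$, the assumption $t_*>T$ is therefore false. So $t_*\le T$, and Prop.~\ref{prop:criterion} provides the solutions.

If the excess mass is positive, \eqref{eq:sideris} holds for small $k$. The condition is clearly open. To see that it is dense, first approximate a smooth datum by one whose perturbation is supported in $B_{R'}$ with $R'<R$. Then add to the density an arbitrarily small non-negative bump supported in $B_R\cap\{x_1>R'\}$. With $\vn=\ve_1$, this bump dominates the integral for large $k$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:baire}]
Take $\vn=\ve_1$ and the constant bound $V=Ck^{-(n+1)/2}$, which is valid for $R+\ov ct<L/2$. Define
$$
\ell_k(\rho_0,\vm_0):=k^{\frac{n+3}2}G_k(0).
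$$
By \eqref{eq:riccati}, $y:=G_k/V$ satisfies $\dot y\ge c_0k\min\{y^2,y^\beta\}$ and $y(0)=\ell_k/(Ck)$. If $\ell_k>0$, it blows up before the time $C(1/k+1/\ell_k)$. Hence
\begin{equation}\label{eq:lifespan}
t_*\le C\Big(\frac1k+\frac1{\ell_k}\Big)
\end{equation}
whenever $\ell_k>0$ and the right-hand side is less than $(L/2-R)/\ov c$. So every datum in the intersection of the sets
$$
O_M:=\{(\rho_0,\vm_0)\in X\,|\,\ell_k(\rho_0,\vm_0)>M\text{ for some }k>M\},\qquad M\in\N,
$$
has $t_*=0$ and is wild. These sets are open. By Baire's theorem it remains to show that they are dense.

Let $(\rho_0-\ov\rho,\vm_0)\in\Cc(B_R)$. Then $\ell_k(\rho_0,\vm_0)\to0$ as $k\to\infty$. Fix a non-trivial smooth function $\varphi\ge0$ supported in $\{-2<y_1<-1,\ |\vy'|^2<R\}$, and set
$$\varphi_k(\vx):=\varphi\big(k(x_1-R),\sqrt k\,\vx'\big).$$
For large $k$ this function is supported in $B_R$, and
$$
\|\varphi_k\|_{W^{s,r}}\le Ck^{s-\frac{n+1}{2r}},\qquad\ell_k(\rho_0+\lambda\varphi_k,\vm_0)=\ell_k(\rho_0,\vm_0)+c_\varphi\lambda k
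$$
with $c_\varphi>0$. Choose $\lambda=2M/(c_\varphi k)$. For large $k$ the new datum lies in $O_M$. Its distance from the old one is at most $CMk^{s-1-\frac{n+1}{2r}}$, which tends to zero.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:bounded}}

Here the energy is extracted from a sequence of weak but fine shear flows. Fix $A:=400$, and for $\delta\in(0,1]$ set
$$
\tau_j:=2^{-j},\qquad r_j:=\tau_j^{1/3},\qquad\widetilde\vu_j(\vx):=\delta\sin\Big(\frac{Ax_1}{\delta\tau_j}\Big)\ve_2 .
$$

\begin{prop}\label{prop:shear}
For every $\ov\rho>0$ there is $c_*>0$ with the following property. Let $(\rho_0,\rho_0\vu_0)\in L^\infty$ with ${\rm ess\,inf}\,\rho_0>0$. Suppose that for some $\ov\vu\in\R^n$, $\delta\in(0,1]$ and points $\vx_j$
\begin{equation}\label{eq:shear}
\limsup_{j\to\infty}\ r_j^{-n}\int_{B_{r_j}(\vx_j)}\Big(\half\rho_0|\vu_0-\ov\vu-\widetilde\vu_j|^2+H(\rho_0)\Big)\dx<c_*\delta^2 .
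\end{equation}
Then $t_*=0$.
\end{prop}

\begin{proof}
The time $t_*$ is invariant under Galilean transformations, so let $\ov\vu=0$. Put $\theta:=c_*\delta^2/(A+1)$. We show that there is $t_1>0$ such that, for every $g_0$ and all sufficiently small $\ep$,
$$g(t)>\theta t\qquad\text{on }[0,t_1].$$
Lemma~\ref{lemma:limit} then gives $t_*=0$.

Suppose that $\tau\le t_1$ is the first time with $g(\tau)=\theta\tau$. Choose $j$ with $\tau\le\tau_j<2\tau$, and write $r=r_j$ and $\widetilde\vu=\widetilde\vu_j$. Since $\tau\ge g_0/\theta$, only finitely many $j$ occur for a given $g_0$.

\emph{Step 1: Little is transported before time $\tau$.} For $t\le\tau$ we have $g(\tau)/g(t)\le\tau/t$. Therefore
$$
\int_0^\tau t^b\,\frac{\dot g}g\dt=\int_0^\tau bt^{b-1}\log\frac{g(\tau)}{g(t)}\dt\le\frac{\tau^b}b .
$$
By \eqref{eq:Lambda} and Lemma~\ref{lemma:velocity}\,(c),
\begin{equation}\label{eq:transport}
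\int_0^\tau(1+\|\vu\|_\infty)\dt\le C\tau^b+o(1).
\end{equation}
Because $b\ge2/5>1/3$, this is an arbitrarily small fraction of $r$ if $t_1$ is small.

\emph{Step 2: The shear flow persists.} By Lemma~\ref{lemma:pointwise}\,(a), $|\vq|\le C_0(1+|\vu|)\eta$. With $\zeta$ as in the proof of Prop.~\ref{prop:speed}, let
$$
W:=\zeta\Big(\frac{Y-|\vx-\vx_j|}{r/4}\Big),\qquad Y(0)=r,\qquad\dot Y=-C_0(1+\|\vu\|_\infty).
$$
Then $\eta\,\partial_tW+\vq\cdot\Grad W\le0$. By \eqref{eq:transport}, $W=1$ on $B_{r/2}(\vx_j)$ up to time $\tau$, and
$$\int_0^\tau g\|\Grad W\|_\infty\|\vv\|_\infty\dt\le\theta\tau .$$
Moreover $\|\Grad\widetilde\vu\|_\infty\le A/\tau$ and $\tau\le r^3\le r^n$. So \eqref{eq:relative}, \eqref{eq:shear} and Gronwall's lemma give, for $t\le\tau$,
$$
e(t)\le e^{2A}\big(c_*\delta^2r^n+(A+1)\theta\tau+o(1)\big)\le3e^{2A}c_*\delta^2r^n .
$$
By Lemma~\ref{lemma:pointwise}\,(a), we can fix $c_*$, depending only on $\ov\rho$ and $p$, so that
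\begin{equation}\label{eq:bad}
\big|B_{r/2}(\vx_j)\cap\{|\vu-\widetilde\vu|>\delta/10\}\big|<\tfrac18|B_{r/4}| .
\end{equation}

\emph{Step 3: The shear flow amplifies $g$.} Let $\ell:=\delta\tau_j/A$, which is much smaller than $r$. On at least a quarter of $B_{r/4}(\vx_j)$ we have $\sin(x_1/\ell)\ge\frac12$. By \eqref{eq:bad}, at each time $t\le\tau$ this set contains a point $\vx$ such that $|\vu-\widetilde\vu|\le\delta/10$ both at $\vx$ and at $\vy:=\vx+\pi\ell(\ve_1+\ve_2)$. Since $\widetilde\vu(\vy)=-\widetilde\vu(\vx)$,
$$\big(\vu(\vy)-\vu(\vx)\big)\cdot(\vy-\vx)\le-\half\pi\ell\delta .$$
By \eqref{eq:osl}, $\Lambda(t)\ge\delta/(4\pi\ell)>A/(8\pi\tau)$. With \eqref{eq:Lambda} we arrive at
$$
7<\frac A{16\pi}\le\int_{\tau/2}^\tau\Lambda\dt\le\frac\tau2+4\log\frac{g(\tau)}{g(\tau/2)}+o(1)\le\frac12+4\log2+o(1)<4,
$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:bounded}]
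The data which satisfy \eqref{eq:shear} for some $\ov\rho,\ov\vu,\delta,(\vx_j)$ form an open set in $L^\infty$. They are wild by Props.~\ref{prop:shear} and \ref{prop:criterion}.

To prove density, let $(\rho_0,\rho_0\vu_0)$ be any bounded datum with ${\rm ess\,inf}\,\rho_0>0$. Let $\vx_*$ be a Lebesgue point of $(\rho_0,\vu_0)$, with value $(\ov\rho,\ov\vu)$. For large $j$, the balls $B_{r_j}(\vx_j)$ with $\vx_j:=\vx_*+20r_j\ve_1$ are pairwise disjoint. Add $\widetilde\vu_j$ to $\vu_0$ on the $j$-th ball. This changes the momentum by at most $\delta\|\rho_0\|_\infty$, and the upper limit in \eqref{eq:shear} becomes zero.
\end{proof}

\section{Comparison with \texorpdfstring{\cite{BM}}{[BM]} and further remarks}\label{sec:remarks}

The result of \cite{BM} says that wild data are dense in $L^r$, $r<\infty$. Thm.~\ref{thm:bounded} replaces this by an open and dense set in $L^\infty$, and Thm.~\ref{thm:baire} gives residual sets in separable spaces. In both cases the solutions are global and satisfy \eqref{eq:energy} for $t>0$. The solutions of \cite{BM} have one property which ours may lack, namely boundedness up to $t=0$. Thm.~\ref{thm:smooth} has no counterpart in \cite{BM}, and in contrast to \cite{CKMS} it needs no information on how the singularity forms.

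We point out what has not been proven.
\begin{itemize}
\item For smooth data in Thm.~\ref{thm:smooth}, the solutions are classical up to the first singular time, which is at most $t_*$. Between that time and $t_*$ they conserve the total energy, but we do not know that the flux in \eqref{eq:energy} is integrable there. By Prop.~\ref{prop:criterion}\,(a), any admissible weak solution in the sense of \cite{BM} coincides with ours on this interval for as long as it exists.
\item Thm.~\ref{thm:baire} uses the constant state outside $B_R$. Whether wild data are residual in all of $L^r(\T^n)$, $r<\infty$, remains open. By weak-strong uniqueness, a necessary condition for the stronger statement that $\{t_*<T\}$ contains an open and dense set is that the data with a classical solution on $[0,T]$ are nowhere dense.
\end{itemize}

\appendix
\section{Pointwise inequalities}

Below we write $\ov p=p(\ov\rho)$ and $\eta=\half\rho|\vv|^2+H(\rho)$. We use the identities
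\begin{equation}\label{eq:H}
p-\ov p=\ov c^{\,2}(\rho-\ov\rho)+(\gamma-1)H=\rho H'-H,\qquad H''=p'/\rho .
\end{equation}

\begin{lemma}\label{lemma:pointwise}
For $\rho>0$, $\vv\in\R^n$ and $|\vn|=1$ the following hold, with $C$ depending only on $\ov\rho$ and $p$.
\begin{enumerate}
\item $\min\{|\vv|^2,1\}\le C\eta$ and $|p-\ov p|\,|\vv|\le C(1+|\vv|)\eta$.
\item $(\eta+p-\ov p)\,\vv\cdot\vn\le\big(\ov c+\gamma(\vv\cdot\vn)_+\big)\eta$.
\item $|\rho-\ov\rho|+\rho|\vv\cdot\vn|\le C(Q^{1/2}+Q^{1/\beta})$, where $Q=\rho(\vv\cdot\vn)^2+(\gamma-1)H$ and $\beta=\frac{2\gamma}{\gamma+1}$. This also holds at vacuum.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $H$ is comparable to $(\rho-\ov\rho)^2$ for $\rho\le2\ov\rho$, and to $\rho^\gamma$ for $\rho\ge2\ov\rho$. With \eqref{eq:H} this gives (a). It also gives (c), because $\rho|\vv\cdot\vn|\le\sqrt{\rho Q}$.

For (b) write $v=\vv\cdot\vn$. If $v\ge0$ and $\rho\le\ov\rho$, the left-hand side is at most $\eta v$. If $v\ge0$ and $\rho>\ov\rho$, then $H\ge\ov c^{\,2}(\rho-\ov\rho)^2/(2\rho)$ since $p'$ is increasing. Hence
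$$\ov c^{\,2}(\rho-\ov\rho)v\le\ov c\sqrt{2\rho H}\,v\le\ov c\,\eta,$$
and (b) follows from \eqref{eq:H}.

If $v<0$, we write the left-hand side as $\rho v(\half|\vv|^2+H')$. It is non-positive for $\rho\ge\ov\rho$. For $\rho<\ov\rho$, the function $2\ov c^{\,2}H-\rho(H')^2$ has the derivative $H'(2\ov c^{\,2}-2p'-H')<0$ and vanishes at $\ov\rho$, so it is positive. Thus $\rho|v||H'|\le\ov c\sqrt{2\rho H}\,|v|\le\ov c\,\eta$.
\end{proof}

\end{document}
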